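\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\WA}{\mathbb{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\diag}{diag}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1}\par\nopagebreak\smallskip}
\newcommand{\topic}[1]{\par\medskip\noindent\textit{#1}}

\begin{document}

\title[Mode stability for NLS in all dimensions]{Mode stability for self-similar blowup of slightly supercritical NLS in all dimensions}
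\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
High-energy mode stability of the Bahri--Martel--Rapha\"el self-similar profiles for slightly mass-supercritical NLS was obtained by Z.~Li for $d\le10$. We prove it for every $d\ge1$, and in $\dot H^\sigma$ for each $\sigma<d/2$. Asymptotic stability of this blowup in all dimensions follows. The main step is to show that, in any dimension, the linearized operator around the mass-critical ground state has neither nonzero eigenvalues nor threshold resonances.

No numerical input is used. The Virial coercivity behind the earlier proof turns out to be false in high dimensions. We replace it by a Darboux transformation built on the pseudo-conformal symmetry, which reduces the radial problem to one pointwise inequality for the ground state, and by a compactness argument for the Birman--Schwinger operator in the Wiener algebra.
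\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting and background}
We study the focusing nonlinear Schr\"odinger equation
\begin{equation}\tag{NLS}\label{NLS}
i\pa_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\RR^d,\quad d\ge1,
\end{equation}
in the slightly mass-supercritical range $0<s_c:=\frac d2-\frac2{p-1}\ll1$. Bahri--Martel--Rapha\"el \cite{BMR} found a small $b=b(s_c)>0$ and a radial finite-energy solution of
\begin{equation}\label{eq:Qb}
\Delta Q_b-Q_b+ib\Big(\frac2{p-1}Q_b+x\cdot\nabla Q_b\Big)+|Q_b|^{p-1}Q_b=0,
\end{equation}
which is the profile of a self-similar blowup solution of \eqref{NLS}. In self-similar variables, the linearized operator at $Q_b$ is
\begin{equation}\label{eq:Hb}
\calH_b=(\Delta-1)\sigma_3+ib(\Lambda_0-s_c)+\calV_b,\qquad
\calV_b=\begin{pmatrix}W_{1,b}&W_{2,b}\\-\overline{W_{2,b}}&-W_{1,b}\end{pmatrix},
\end{equation}
where $\sigma_3=\diag(1,-1)$, $\Lambda_0=\frac d2+x\cdot\nabla$, and
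\[
W_{1,b}=\tfrac{p+1}2|Q_b|^{p-1},\qquad W_{2,b}=\tfrac{p-1}2|Q_b|^{p-3}Q_b^2 .
\]
As $s_c\to0$, we have $b\to0$ and $Q_b$ tends to the mass-critical ground state $Q$, the positive radial $H^1$ solution of
\[
\Delta Q-Q+Q^{p_0}=0,\qquad p_0=1+\tfrac4d .
\]
The formal limit of $\calH_b$ is $\calH_0=(\Delta-1)\sigma_3+\calV_0$, where $\calV_0$ is given by \eqref{eq:Hb} with $(Q,p_0)$ in place of $(Q_b,p)$.

Stable blowup at the self-similar rate in this range was discovered by Merle--Rapha\"el--Szeftel \cite{MRS}. The asymptotic stability of $Q_b$ is the subject of three papers by Z.~Li. The first \cite{Li0} reduces it to \emph{mode stability}, the property that all unstable modes of $\calH_b$ come from symmetries. The second \cite{Li1} proves mode stability near the origin of the spectral plane. Both hold in every dimension. The third \cite{Li2} excludes unstable eigenvalues away from the origin, in $\dot H^\sigma$ with $s_c<\sigma<s_c+b^{d+4}$, and determines the spectrum of $\calH_0$. It is restricted to $d\le10$.

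This restriction comes from the \emph{spectral property} of Merle--Rapha\"el \cite{MR}, namely the coercivity of the Virial operators
\begin{equation}\label{eq:L12}
L_1=-\Delta+\tfrac2dp_0\,Q^{\frac4d-1}x\cdot\nabla Q,\qquad L_2=-\Delta+\tfrac2d\,Q^{\frac4d-1}x\cdot\nabla Q
\end{equation}
under orthogonality to certain functions in the spherical classes $0$ and $1$. It is proved for $d=1$ in \cite{MR}. It was checked numerically for $2\le d\le10$, and for radial functions when $d=11,12$, in \cite{FMR,YRZ}. Our purpose is to remove both the bound on the dimension and the numerical input.

\topic{Spectrum of linearized ground states.} For a power nonlinearity, the generalized kernel was identified by Weinstein \cite{Wei} and Kwong \cite{Kwong}; see also \cite{CGNT}. In dimension one, the rest of the spectrum for $p\ge5$ was determined by Perelman \cite{Per} and Krieger--Schlag \cite{KS}, using the explicit soliton. The three-dimensional cubic case was settled with computer assistance through \cite{MS,CHS,LY1,LY2}. Collot--Germain--Pacherie \cite{CGP} excluded embedded eigenvalues for general nonlinearities in dimension one. Recently Kim \cite{Kim} excluded non-threshold embedded eigenvalues for all energy-subcritical powers in all dimensions. His theorem does not cover eigenvalues in the spectral gap (internal modes) or the thresholds, which are the main difficulty here.

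\subsection{Main results}
The first theorem is a Liouville property for $\calH_0$.

\begin{theorem}[Spectrum of $\calH_0$]\label{thm:H0}
Let $d\ge1$ and $\lambda\in\CC\setminus\{0\}$. Let $Y\in(L^2_{\rm loc}(\RR^d))^2$ solve $\calH_0Y=\lambda Y$ and satisfy, as $R\to\infty$,
\begin{equation}\label{eq:growth}
\int_{|x|\le R}|Y|^2dx=\begin{cases}o(R)&\text{if }\lambda\ne\pm1,\\ o(R^d)&\text{if }\lambda=\pm1,\ d\ge3,\\ O(R^d)&\text{if }\lambda=\pm1,\ d\le2.\end{cases}
\end{equation}
Then $Y=0$. In particular, the spectrum of $\calH_0$ on $(L^2)^2$ is $(-\infty,-1]\cup\{0\}\cup[1,\infty)$, the only eigenvalue is $0$, and the thresholds $\pm1$ are not resonances.
\end{theorem}

\begin{theorem}[High-energy mode stability of $\calH_b$]\label{thm:Hb}
Let $d\ge1$, $0<\sigma_0<\frac d2$ and $\delta>0$. There is $s_c^*=s_c^*(d,\sigma_0,\delta)>0$ such that the following holds for $0<s_c\le s_c^*$ and $0<\sigma\le\sigma_0$. If
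\begin{equation}\label{eq:eigenHb}
\calH_bY=\lambda Y,\qquad 0\ne Y\in(\dot H^\sigma)^2,\qquad \Im\lambda<b(\sigma-s_c),
\end{equation}
then $|\lambda|<\delta$, and $Y$ has no component in the spherical classes $l\ge2$. In particular,
\[
\sigma_{\rm disc}\big(\calH_b|_{(\dot H^\sigma)^2}\big)\cap\{z\in\CC:\ \Im z<b(\sigma-s_c),\ |z|\ge\delta\}=\emptyset .
\]
\end{theorem}

By \cite[Theorem 1.1]{Li1}, for every $d\ge1$ there is $\delta(d)>0$ such that statement (1) below holds inside the disc $|z|\le\delta(d)$. Theorem \ref{thm:Hb}, with $\delta=\delta(d)$ and $\sigma_0=\frac14$, therefore gives (1) in full. Statement (1) is \cite[Assumption 1.2]{Li0}. Under this assumption, (2) and (3) are proved for every $d\ge1$ in \cite[Theorems 1.4 and 1.5(ii)]{Li0}. We thus obtain the following result.

\begin{theorem}[Asymptotic stability in all dimensions]\label{thm:stab}
Let $d\ge1$, and let $s_c>0$ be small enough depending on $d$.
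\begin{enumerate}
\item For $0<\sigma-s_c\ll1$,
\[
\sigma_{\rm disc}\big(\calH_b|_{(\dot H^\sigma)^2}\big)\cap\{\Im z<b(\sigma-s_c)\}=\{0,-ib,-2ib\},
\]
and the corresponding Riesz projections have ranks $1$, $d$, $1$.
\item Let $0<\sigma-s_c\ll1$ and let $v_0$ be small in $\dot H^\sigma$. There are parameters with $|\lambda_0-1|+|x_0|+|\theta_0|\lesssim\|v_0\|_{\dot H^\sigma}$ such that the solution of \eqref{NLS} with data $Q_b+v_0$ blows up at $T=\lambda_0^2/2b$, and
\[
u(t,x)=\frac{e^{-i\left[\frac1{2b}\ln\left(\frac1{2b}-\lambda_0^{-2}t\right)+\theta_0\right]}}{(\lambda_0^2-2bt)^{\frac1{p-1}}}\,(Q_b+\varepsilon)\Big(t,\frac{x-x_0}{\sqrt{\lambda_0^2-2bt}}\Big)
\]
with $\|\varepsilon(t)\|_{\dot H^\sigma}\lesssim(T-t)^{\frac{\sigma-s_c}2}$.
\item There is a nonempty open set of data in $H^1$ whose solutions blow up with such a decomposition. For some $0<\sigma-s_c\ll1$ they satisfy
\[
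\|\varepsilon(t)\|_{\dot H^\sigma\cap\dot H^1}\lesssim(T-t)^{\frac{\sigma-s_c}2},\qquad \|u(t)\|_{\dot H^{s_c}}\sim|\log(T-t)|^{\frac12}\quad\text{as }t\to T.
\]
\end{enumerate}
\end{theorem}

These theorems cannot be reached by verifying the spectral property in more dimensions.

\begin{proposition}[Failure of the spectral property]\label{prop:fail}
For $d\ge260$ there is $v\in H^1(\RR^d)$ in the spherical class $l=2$ such that $(L_1v,v)_{L^2}\le(L_2v,v)_{L^2}<0$.
\end{proposition}

Such a $v$ satisfies all the orthogonality conditions of \cite{MR} and \cite[Proposition 2.1]{Li2}. The number $260$ is not optimized.

\topic{Comments on Theorem \ref{thm:H0} and Theorem \ref{thm:Hb}.}

\topic{1. Comparison with earlier results.} Theorem \ref{thm:H0} is new for $d\ge11$ and $0<|\lambda|\le1$. For $2\le d\le10$, it replaces the numerically assisted proof of \cite[Theorem 1.1]{Li2} by an analytic one. For $d=2$ it also excludes bounded resonances, which the weighted definition in \cite{Li2} leaves out. The case of real $|\lambda|>1$ is due to Kim \cite{Kim}, and that of non-real $\lambda$ follows from \cite{Wei}. We include both because they take only a few more lines.

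The range of $\sigma$ in Theorem \ref{thm:Hb} is new in every dimension. It gives a gap of order $b$ above the real axis, an extension left open in \cite[Comment 3]{Li2}. The bound $\frac d2$ is the end of the range in which $\dot H^\sigma$ is a space of functions.

\topic{2. The transformed problem.} In the radial class we conjugate by two first-order operators that annihilate $Q$ and $|x|^2Q$. Factorizations of this type go back to \cite{CGNT} in dimension one; see also \cite{Mar}. Kim \cite{Kim} uses the same first factor in higher dimensions, with a different second factor. Our second factor comes from the pseudo-conformal symmetry and removes the whole radial generalized kernel. The resulting system has a pointwise nonnegative matrix potential for $0<\lambda\le1$. For the nonradial classes, we show that $Q^{-2/d}$ is a convex function of $|x|^2$, which allows a comparison with an explicit potential.

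\topic{3. From $\calH_0$ to $\calH_b$.} We use no energy or Virial identity. The Birman--Schwinger formulation for $\calH_b$ is taken from \cite{Li0} and \cite[Appendix B]{Li2}. The plan of treating high energies as a perturbation of $\calH_0$ appears in \cite{Per} for $d=1$, with Jost functions. Our addition is to work in the Wiener algebra, where the free flow decays exactly like $e^{-dbt/2}$ and the slowly decaying tail of $\calV_b$ is negligible. This gives convergence as $b\to0$ at all energies, including the thresholds.

\topic{4. Limitations.} The compactness argument gives no explicit value of $s_c^*$, and no uniformity as $\sigma_0\to\frac d2$. The condition $\sigma-s_c\ll1$ in Theorem \ref{thm:stab} is inherited from \cite{Li0,Li1}. We do not treat ground states with $p\ne p_0$.

\subsection{Structure of the paper}
Section \ref{sec:prelim} states the pointwise bounds and the factorization for $Q$, and the resolvent estimates for $\calH_b$. Theorems \ref{thm:H0} and \ref{thm:Hb} are proved in Section \ref{sec:proof}. Appendix \ref{app:A} proves the pointwise bounds and Proposition \ref{prop:fail}. Appendix \ref{app:B} proves the resolvent estimates.

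\subsection{Notations}
\begin{itemize}
\item We write $r=|x|$ and $\la x\ra=(1+|x|^2)^{1/2}$. Implicit constants may depend on $d$ and $\sigma_0$, but not on $b$ unless indicated. Vector- and matrix-valued functions are measured with scalar notation.
\item $\chi$ is a smooth radial function equal to $1$ for $r\le1$ and to $0$ for $r\ge\frac32$, and $\chi_R=\chi(\cdot/R)$.
\item $\WA$ is the Wiener algebra, with norm $\|f\|_\WA=(2\pi)^{-d}\|\hat f\|_{L^1}$. This norm is dilation invariant, and $H^d\subset\WA\subset L^\infty$.
\item The spherical class $l$ is spanned by products of radial functions with spherical harmonics of degree $l$. For $d=1$, the classes $l=0,1$ are the even and odd functions.
\end{itemize}

\section{Preliminary spectral properties}\label{sec:prelim}

\subsection{Linearization around the ground state}
Set $q=\frac4d$ and $V=Q^q$. Recall that $Q'<0$ for $r>0$, that $Q\sim\la r\ra^{-\frac{d-1}2}e^{-r}$, and that $Q'/Q\to-1$ at infinity. The operators
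\[
L_+=-\Delta+1-p_0V,\qquad L_-=-\Delta+1-V
\]
satisfy $L_-Q=0$, $L_+\nabla Q=0$ and $L_+\Lambda_0Q=-2Q$. The kernel of $\calH_0$ in $L^2$ lies in the classes $l=0,1$; see \cite{Wei,Kwong,CGNT}.

We write a function in the class $l$ as $r^{-\frac{d-1}2}v(r)$ times a spherical harmonic. With $\nu=l+\frac{d-2}2$, the operators $L_\pm$ act on $v$ as
\[
L_{+,l}=-\pa_r^2+\frac{\nu^2-\frac14}{r^2}+1-p_0V,\qquad L_{-,l}=L_{+,l}+qV .
\]
We also use the variable $t=\log r$, and a dot denotes $\pa_t=r\pa_r$. For $\tilde v=r^{-1/2}v$ and any function $m$,
\begin{equation}\label{eq:emden}
r^{3/2}\Big(-\pa_r^2+\frac{m-\frac14}{r^2}\Big)v=-\ddot{\tilde v}+m\tilde v .
\end{equation}

\step{Pointwise bounds.}
Define
\begin{gather*}
k=-\frac{rQ'}Q,\qquad a=k-\frac{d-1}2,\qquad X=r^2V,\\
m_-=\big(a-\tfrac32\big)^2+\dot a,\qquad m_+=\big(a-\tfrac32\big)^2+5\dot a-qX .
\end{gather*}
The following proposition is proved in Appendix \ref{app:A}.

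\begin{proposition}[Pointwise bounds]\label{prop:point}
Let $d\ge1$.
\begin{enumerate}
\item We have $0<\dot k\le2k$, and there is $t_0\in\RR$ such that
\begin{equation}\label{eq:bubble}
X\le\frac{d(d+1)}4\sech^2(t-t_0).
\end{equation}
\item For all $r>0$,
\begin{equation}\label{eq:key}
m_\pm>0,\qquad m_+m_-\ge r^4 .
\end{equation}
\end{enumerate}
\end{proposition}

\step{Factorization in the radial class.}
Let $U=r^{\frac{d-1}2}Q$ and
\[
A=U\pa_rU^{-1}=\pa_r+\frac ar,\qquad S=(rU)\pa_r(rU)^{-1}=\pa_r+\frac{a-1}r,\qquad M_\pm=-\pa_r^2+\frac{m_\pm-\frac14}{r^2}.
\]
A star denotes the formal adjoint in $L^2(dr)$.

\begin{lemma}[Factorization]\label{lem:factor}
As differential operators on $(0,\infty)$,
\[
L_{-,0}=A^*A,\qquad SS^*=M_-,\qquad AL_{+,0}A^*=S^*M_+S .
\]
\end{lemma}

\begin{proof}
Let $\alpha=a/r$ and $\beta=(a-1)/r$, so that $r^2\alpha'=\dot a-a$ and $r^2\beta'=\dot a-a+1$. The first identity follows from $L_{-,0}U=0$. The second follows from $SS^*=-\pa_r^2+\beta^2+\beta'$.

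For real functions $f$ and $W$, integration by parts gives
\[
(\pa_r+f)^*(-\pa_r^2+W)(\pa_r+f)=\pa_r^4-\pa_r\circ(W+f^2-3f')\,\pa_r+(\text{a multiplication operator}).
\]
The operator $AL_{+,0}A^*$ corresponds to $f=-\alpha$ and $W=\alpha^2-\alpha'-qV$. The operator $S^*M_+S$ corresponds to $f=\beta$ and $W=r^{-2}(m_+-\frac14)$. In both cases
\[
r^2(W+f^2-3f')=2a^2-2a+2\dot a-qX,
\]
so the two operators differ by a multiplication operator. Both annihilate the positive function $rU$. Indeed, $S(rU)=0$, while
\[
A^*(rU)=(2a-1)U=-2r^{\frac{d-1}2}\Lambda_0Q,\qquad AL_{+,0}A^*(rU)=4AU=0 .
\]
Hence they coincide.
\end{proof}

\step{Behavior at infinity.}

\begin{lemma}\label{lem:asymp}
Let $\lambda\in\CC\setminus(-\infty,0]$, and let $(u,w)\ne0$ solve
\begin{equation}\label{eq:uw}
L_{+,l}u=\lambda w,\qquad L_{-,l}w=\lambda u .
\end{equation}
Assume that $\int_1^R(|u|^2+|w|^2)dr$ obeys the bound in \eqref{eq:growth}. Then, as $r\to\infty$:
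\begin{enumerate}
\item If $\lambda\notin[1,\infty)$, then $u,w,u',w'$ decay exponentially.
\item If $\lambda=1$, then $|u|+|w|+r|u'|+r|w'|=O(r^{\frac12-|\nu|})$, and $u-w$ decays exponentially.
\item If $\lambda>1$ and $\kappa=\sqrt{1+\lambda}$, then after multiplication by a constant the solution is real and $e^{\kappa r}(u,u',w,w')\to(-1,\kappa,1,-\kappa)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\Big(-\pa_r^2+\frac{\nu^2-\frac14}{r^2}+1\mp\lambda\Big)(u\pm w)=V(p_0u\pm w),
\]
and $V$ decays exponentially. For $\lambda\ne1$, Levinson's theorem \cite[Theorem 1.3.1]{East} gives a basis of four solutions. Two behave like $e^{\pm\sqrt{1+\lambda}\,r}$ in the component $u-w$, and two like $e^{\pm\sqrt{1-\lambda}\,r}$ in the component $u+w$. The condition $o(R)$ excludes the growing and the oscillating ones. This proves (1) and (3).

For $\lambda=1$, use variation of constants to write $u+w=c_1e_1+c_2e_2$. Here $e_2=r^{\frac12-|\nu|}$ and $e_1=r^{\frac12+|\nu|}$, with $e_1=r^{\frac12}\log r$ if $\nu=0$. Levinson's theorem applies to the system for $(c_1,c_2,u-w,u'-w')$. The exponentially growing mode is absent, so $c_1,c_2$ converge exponentially fast and $u-w$, $u'-w'$ decay exponentially. Since $e_1$ violates \eqref{eq:growth}, the limit of $c_1$ is zero. This proves (2).
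\end{proof}

\subsection{Linearization around the self-similar profile}

\mbox{}

\step{Estimates of the potential.}
We need only the following part of the known asymptotics of $Q_b$.

\begin{proposition}[{\cite{BMR,Li1}; see \cite[Proposition 2.3, Corollary 2.4]{Li2}}]\label{prop:Qb}
Let $d\ge1$ and $0<s_c\ll1$. Then $s_c\sim b^{-1}e^{-\pi/b}$, and the solution $Q_b$ of \eqref{eq:Qb} is smooth and nowhere zero. It satisfies $|\pa_r^nQ_b|\lesssim_n\la br\ra^{-n}|Q_b|$ for all $n\ge0$, and
\begin{align*}
|Q_b|&\sim\la r\ra^{-\frac{d-1}2}e^{-r},&&r\le b^{-\frac12},\\
|Q_b|&\lesssim b^{-\frac16}\exp\Big(-\int_0^{\min\{r,2/b\}}\sqrt{1-\tfrac14b^2s^2}\,ds\Big),&&b^{-\frac12}\le r\le4/b,\\
|Q_b|&\sim b^{-\frac12}e^{-\frac\pi{2b}}r^{-\frac2{p-1}},&&r\ge4/b .
\end{align*}
Moreover, $\calV_b\to\calV_0$ locally uniformly as $s_c\to0$.
\end{proposition}

The integral above is at least $\frac\pi4\min\{r,2/b\}$, so $|Q_b|\lesssim e^{-r/6}$ for $r\le6/b$. By the chain rule, together with interior elliptic estimates for $r\le1$, we have $|\pa^\alpha\calV_b|\lesssim_\alpha\la br\ra^{-|\alpha|}|Q_b|^{p-1}$. Hence, for some $c=c(d)>0$,
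\begin{equation}\label{eq:Vb}
|\pa^\alpha\calV_b|\lesssim_\alpha e^{-cr}\quad(r\le6/b),\qquad
|\pa^\alpha\calV_b|\lesssim_\alpha e^{-c/b}r^{-2-|\alpha|}\quad(r\ge4/b).
\end{equation}
We fix
\[
\rho=\la x\ra^{-2d-3},\qquad\calU_b=\rho^{-2}\chi_{4/b}\calV_b,\qquad\calU_0=\rho^{-2}\calV_0 .
\]
By \eqref{eq:Vb} and the local convergence, $\calU_b\to\calU_0$ in $H^d$, and therefore in $\WA$.

\step{The free resolvent.}
The operator $\Delta_b=\Delta+ib\Lambda_0$ generates the group
\begin{equation}\label{eq:group}
(e^{it\Delta_b}f)(x)=e^{-\frac{dbt}2}\big(e^{i\tau\Delta}f\big)(e^{-bt}x),\qquad\tau=\frac{1-e^{-2bt}}{2b},
\end{equation}
as one checks by differentiation; see also \cite[Section 2.1]{Li0}. Consequently
\begin{equation}\label{eq:decay}
\|e^{it\Delta_b}f\|_{\dot H^\sigma}=e^{-\sigma bt}\|f\|_{\dot H^\sigma},\qquad
\|e^{it\Delta_b}f\|_\WA=e^{-\frac{dbt}2}\|f\|_\WA .
\end{equation}
Let $\calH_b^{\rm f}=(\Delta-1)\sigma_3+ib\Lambda_0$ and define
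\[
R_b(E)=-i\int_0^\infty e^{-itE}e^{it\Delta_b}dt,\qquad
\calS_b(z)=-i\int_0^\infty e^{-itz}e^{it\calH_b^{\rm f}}dt .
\]
Their components are related by
\begin{equation}\label{eq:SR}
\calS_b(z)F=\Big(R_b(1+z)F^{(1)},\ -\overline{R_b(1-\bar z)\overline{F^{(2)}}}\Big).
\end{equation}
By \eqref{eq:decay}, $\calS_b(z)$ is bounded on $\dot H^\sigma$ for $\Im z<b\sigma$. For fixed $\sigma_0<\frac d2$, we also have
\begin{equation}\label{eq:SA}
\|\calS_b(z)\|_{\WA\to\WA}\lesssim b^{-1}\qquad\text{for }\Im z\le\sigma_0b .
\end{equation}
The next two lemmas are proved in Appendix \ref{app:B}.

\begin{lemma}[A priori estimate for eigenfunctions]\label{lem:apriori}
Let $0<\sigma\le\sigma_0<\frac d2$, and let $s_c$ be small depending on $d$ and $\sigma_0$. Let $Y$ satisfy \eqref{eq:eigenHb} and set $z=\lambda+ibs_c$. Then $Y\in\WA$, and $Z=\rho Y$ satisfies
\[
\|Z+\rho\calS_b(z)\rho\,\calU_bZ\|_\WA\lesssim b^{-2}e^{-c/b}\|Z\|_\WA .
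\]
\end{lemma}

For $\Im E<0$, let $G_E$ be the convolution kernel of $(\Delta-E)^{-1}$. For real $E$, let $G_E$ be its limit from the lower half-plane. The only exception is $E=0$ with $d\le2$, where we set $G_0=\frac12|x|$ if $d=1$ and $G_0=\frac1{2\pi}\log|x|$ if $d=2$. Let $\Pi f=\rho\int\rho f$.

\begin{lemma}[Limit of the free resolvent]\label{lem:limit}
For $0<b\le1$ and $\Im E\le\sigma_0b$, there is a decomposition
\[
\rho R_b(E)\rho=K_b(E)+\gamma_b(E)\Pi,\qquad\gamma_b(E)\in\CC,
\]
of operators on $\WA$ with the following properties. Let $b_n\to0$ and $\Im E_n\le\sigma_0b_n$.
\begin{enumerate}
\item If $|E_n|\to\infty$, then $\|K_{b_n}(E_n)\|+|\gamma_{b_n}(E_n)|\to0$.
\item If $E_n\to E\in\CC$, then $K_{b_n}(E_n)$ converges in norm to a compact operator $K_0(E)$.
\item If $E_n\to E$, with $E\ne0$ or $d\ge3$, then $\gamma_{b_n}(E_n)$ has a finite limit $\gamma_0(E)$, and $K_0(E)f+\gamma_0(E)\Pi f=\rho\,G_E*(\rho f)$.
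\item If $E_n\to0$ and $d\le2$, then $|\gamma_{b_n}(E_n)|\to\infty$, and $K_0(0)f=\rho\,G_0*(\rho f)$ whenever $\Pi f=0$.
\end{enumerate}
\end{lemma}

\section{Mode stability by factorization and compactness}\label{sec:proof}

\subsection{Mode stability for $\calH_0$}

\begin{proof}[Proof of Theorem \ref{thm:H0}]
By Weyl's theorem and the analytic Fredholm theorem, $\sigma_{\rm ess}(\calH_0)=(-\infty,-1]\cup[1,\infty)$ and the rest of the spectrum consists of eigenvalues. So it suffices to prove the Liouville statement.

\step{1. Formulation of the problem.}
The solution $Y$ is smooth by elliptic regularity. The functions $u=Y^{(2)}+Y^{(1)}$ and $w=Y^{(2)}-Y^{(1)}$ satisfy $L_+u=\lambda w$ and $L_-w=\lambda u$. Replacing $(w,\lambda)$ by $(-w,-\lambda)$ if necessary, we assume $\lambda\notin(-\infty,0]$.

Suppose $Y\ne0$. Projecting on a suitable spherical harmonic gives a nonzero solution of \eqref{eq:uw}, still denoted by $(u,w)$, to which Lemma \ref{lem:asymp} applies. Near the origin, $u$ and $w$ are $r^{\nu+\frac12}$ times smooth even functions. When $\lambda$ is real we take $u,w$ real. Note that $w\ne0$, since $\lambda u=L_{-,l}w$.

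For later use, the function $\psi=-r^{\frac{d-1}2}Q'$ is positive and solves $L_{+,1}\psi=0$. Hence
\begin{equation}\label{eq:Lpos}
L_{+,l}\ge0,\qquad L_{-,l}>0\qquad\text{for }l\ge1 .
\end{equation}

\step{2. The transformed problem in the radial class.}
For $l=0$, define
\[
\eta=Aw,\qquad g=S\eta,\qquad h=\lambda^{-1}M_+g .
\]
Lemma \ref{lem:factor} gives $A^*\eta=\lambda u$ and $S^*h=\lambda^{-1}AL_{+,0}A^*\eta=\lambda\eta$. Therefore
\begin{equation}\label{eq:gh}
M_+g=\lambda h,\qquad M_-h=\lambda g .
\end{equation}
If $h=0$, then $\eta=0$, and so $u=0$ and $w=0$. Thus $h\ne0$.

Since $w/U$ is smooth and even, $g=rU\pa_r\big(r^{-1}\pa_r(w/U)\big)$ is $r^{\frac{d+3}2}$ times a smooth even function. The same holds for $h$, because $m_+$ is smooth and even with $m_+(0)=(\frac{d+2}2)^2$. At infinity $a/r\to1$, and all derivatives of $a/r$ are bounded by the Riccati equation for $U'/U$. Using \eqref{eq:uw} to express higher derivatives, we get
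\begin{equation}\label{eq:ghbound}
|g|+|h|+|g'|+|h'|\lesssim_\lambda|u|+|w|+|u'|+|w'|\qquad\text{for }r\ge1 .
\end{equation}

\step{3. Rigidity for $0<\lambda\le1$.}

\textit{(i) The class $l=0$.} By \eqref{eq:emden}, the system \eqref{eq:gh} reads
\[
\ddot{\tilde g}=m_+\tilde g-\lambda r^2\tilde h,\qquad\ddot{\tilde h}=m_-\tilde h-\lambda r^2\tilde g .
\]
Hence \eqref{eq:key} gives
\[
\tfrac12\pa_t^2(\tilde g^2+\tilde h^2)\ge m_+\tilde g^2+m_-\tilde h^2-2\lambda r^2\tilde g\tilde h\ge0 .
\]
The convex function $\tilde g^2+\tilde h^2$ tends to $0$ as $t\to-\infty$. It is bounded as $t\to+\infty$, by \eqref{eq:ghbound} and Lemma \ref{lem:asymp}. It therefore vanishes identically, which contradicts $h\ne0$.

\smallskip
\textit{(ii) The classes $l\ge1$.} Now $\nu\ge\frac d2$, and $\tilde u,\tilde w\in H^1(\RR)$ by Lemma \ref{lem:asymp}. The quadratic forms of $L_{\pm,l}-1$ are
\[
\calK_+[v]=\int_\RR\big(\dot{\tilde v}^2+(\nu^2-p_0X)\tilde v^2\big)dt,\qquad
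\calK_-[v]=\int_\RR\big(\dot{\tilde v}^2+(\nu^2-X)\tilde v^2\big)dt .
\]
We compare them with P\"oschl--Teller operators. For $N\ge0$, let
\[
H_N=-\pa_t^2+\nu^2-N(N+1)\sech^2(t-t_0).
\]
The operator $H_\nu$ annihilates the positive function $\sech^\nu(t-t_0)$, so $H_\nu\ge0$. The operator $H_{\nu+1}$ annihilates $(\tanh\cdot\sech^\nu)(t-t_0)$, which has one sign on each side of $t_0$. So $H_{\nu+1}\ge0$ on functions vanishing at $t_0$. By \eqref{eq:bubble},
\[
X<\frac d2\Big(\frac d2+1\Big)\sech^2(t-t_0),\qquad p_0X<\Big(\frac d2+1\Big)\Big(\frac d2+2\Big)\sech^2(t-t_0).
\]
It follows that $\calK_-[w]>0$. It also follows that $\calK_+[v]\ge0$ for all $v$ if $l\ge2$, and for all $v$ with $\tilde v(t_0)=0$ if $l=1$.

If $l\ge2$, let $v=u$. If $l=1$, let $v=u+c\psi$, with $c$ chosen so that $\tilde v(t_0)=0$. In the latter case $\lambda\int w\psi=\int\psi L_{+,1}u=0$. So in both cases $L_{+,l}v=\lambda w$ and $\int w(v-u)=0$. Testing the equations with $v$ and $w$, we obtain
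\[
0<\calK_+[v]+\calK_-[w]=\int_0^\infty\big(v(\lambda w-v)+w(\lambda v-w)\big)dr\le0 .
\]
The integrals converge also for $\lambda=1$, because $v-w$ then decays exponentially. This is a contradiction.

\step{4. Rigidity for $\lambda\notin(0,1]$.}
For $l=0$, let $P_\pm=M_\pm$. For $l\ge1$, let $P_\pm=L_{\pm,l}$ and $(g,h)=(u,w)$. In both cases
\[
P_+g=\lambda h,\qquad P_-h=\lambda g,\qquad h\ne0 .
\]
The functions $g,h$ vanish at the origin and decay exponentially, together with their derivatives. By \eqref{eq:emden}, \eqref{eq:key} and \eqref{eq:Lpos}, we have $P_+\ge0$ and $P_->0$.

Testing the equations gives $\lambda\int g\bar h>0$ and $\lambda\int h\bar g\ge0$. Hence $\lambda/\bar\lambda>0$, and $\lambda$ is real.

It remains to treat $\lambda>1$, where we use the last-zero argument of \cite{CGP,Kim}. Normalize as in Lemma \ref{lem:asymp}(3). We claim that $gh<0$ for large $r$. This is clear for $l\ge1$. For $l=0$ we have $e^{\kappa r}\eta\to1-\kappa<0$. From $S+A^*=(2a-1)/r$ and $S^*h=\lambda\eta$ we get
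\[
g=\frac{2a-1}r\,\eta-\lambda u,\qquad rUh=\lambda\int_r^\infty sU(s)\eta(s)\,ds .
\]
Thus $e^{\kappa r}g\to(\kappa-1)^2>0$, while $h<0$ for large $r$. This proves the claim.

Let $(r_0,\infty)$, with $r_0\ge0$, be the largest such interval on which $gh<0$. One of $g,h$ vanishes at $r_0$; say $g$ does, the other case being identical. The quadratic form of $P_+$ at $g\mathbf 1_{(r_0,\infty)}$ equals $\lambda\int_{r_0}^\infty gh<0$. This contradicts $P_+\ge0$ and completes the proof.
\end{proof}

\subsection{High-energy mode stability for $\calH_b$}

\begin{proof}[Proof of Theorem \ref{thm:Hb}]
\mbox{}

\step{1. Formulation of the problem.}
Suppose the theorem fails. Then there are $s_{c,n}\to0$, with $b_n\to0$, exponents $\sigma_n\le\sigma_0$, and solutions $(\lambda_n,Y_n)$ of \eqref{eq:eigenHb}, such that one of the following holds for all $n$:
\begin{itemize}
\item[(a)] $|\lambda_n|\ge\delta$;
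\item[(b)] $Y_n$ has no component in the classes $l=0,1$.
\end{itemize}
For (b), we used that the projections on spherical classes are bounded on $\dot H^\sigma$ and commute with $\calH_b$.

Let $z_n=\lambda_n+ib_ns_{c,n}$, so that $\Im z_n<\sigma_0b_n$. By Lemma \ref{lem:apriori}, we may normalize $Z_n=\rho Y_n$ so that
\begin{equation}\label{eq:Zn}
\|Z_n\|_\WA=1,\qquad Z_n+\rho\calS_{b_n}(z_n)\rho\,F_n\to0\ \text{ in }\WA,\qquad F_n:=\calU_{b_n}Z_n .
\end{equation}
The sequence $F_n$ is bounded in $\WA$. By \eqref{eq:SR} and Lemma \ref{lem:limit}(1), no subsequence of $|z_n|$ tends to infinity. So we may assume $z_n\to z$, with $\Im z\le0$.

\step{2. Passage to the limit.}
With $E_n=1+z_n$, the first component of \eqref{eq:Zn} is
\begin{equation}\label{eq:Zn1}
Z_n^{(1)}=-K_{b_n}(E_n)F_n^{(1)}-\gamma_{b_n}(E_n)\Pi F_n^{(1)}+o(1).
\end{equation}
The first term on the right is precompact by Lemma \ref{lem:limit}(2). The second is therefore bounded, and it is a multiple of $\rho$. Hence both converge along a subsequence. The same argument applies to $\overline{Z_n^{(2)}}$, with $E_n=1-\bar z_n$ and the opposite sign. Thus we may assume that $Z_n\to Z$ in $\WA$, with $\|Z\|_\WA=1$, and that $F_n\to\calU_0Z$.

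Set $Y=Z/\rho\ne0$ and $f=\calV_0Y=\rho\,\calU_0Z$. The function $f$ is continuous and decays exponentially, because $Y$ grows at most polynomially. By Lemma \ref{lem:limit},
\begin{equation}\label{eq:limit}
Y^{(1)}=-G_{1+z}*f^{(1)}+c_1,\qquad\overline{Y^{(2)}}=G_{1-\bar z}*\overline{f^{(2)}}+c_2 .
\end{equation}
Here the constant $c_j$ is zero, unless $d\le2$ and the corresponding energy $1+z$ or $1-\bar z$ vanishes. In that case $|\gamma_{b_n}(E_n)|\to\infty$, and the boundedness of the second term in \eqref{eq:Zn1} forces $\int f^{(j)}=0$. In all cases, \eqref{eq:limit} gives $\calH_0Y=zY$.

\step{3. Behavior of the limit at infinity.}
We check that $Y$ satisfies \eqref{eq:growth} with $\lambda=z$. A component in \eqref{eq:limit} whose energy lies outside $(-\infty,0]$ decays exponentially, together with its gradient. At most one of the two energies lies in $(-\infty,0]$, and then $z$ is real. Let $Y^{(j)}$ be the corresponding component.

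Suppose this energy is $0$, that is, $z=\pm1$. If $d\ge3$, then $Y^{(j)}=O(r^{2-d})$. If $d\le2$, then $Y^{(j)}$ is bounded, because $\int f^{(j)}=0$. So \eqref{eq:growth} holds.

Suppose the energy is $-\omega^2$ with $\omega>0$. Then $Y^{(j)}$ satisfies the Sommerfeld condition: for one choice of sign,
\[
Y^{(j)}=O(r^{-\frac{d-1}2}),\qquad(\pa_r\mp i\omega)Y^{(j)}=o(r^{-\frac{d-1}2}).
\]
Since $z$ is real, the equation has the form $\Delta Y=\mathcal N(x)Y$ with a real symmetric matrix $\mathcal N$. Green's formula gives
\[
0=\Im\int_{|x|=R}\overline Y\cdot\pa_rY=\pm\omega\int_{|x|=R}|Y^{(j)}|^2+o(1).
\]
Therefore $\int_{|x|\le R}|Y|^2=o(R)$.

\step{4. Rigidity.}
If $z\ne0$, Theorem \ref{thm:H0} gives $Y=0$. If $z=0$, we are in case (b), and $Y$ is an $L^2$ element of $\ker\calH_0$. It then lies in the classes $l=0,1$. But $Y$ is a locally uniform limit of functions with no component in these classes, so again $Y=0$. This contradicts $\|Z\|_\WA=1$.
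\end{proof}

\appendix

\section{Proof of the pointwise bounds}\label{app:A}

We set $s=r^2$ and $y=\frac2{d+2}X$. The equation for $Q$ becomes
\begin{equation}\label{eq:system}
\dot k=k^2-(d-2)k-s+X,\qquad\dot X=(2-qk)X,\qquad\dot s=2s .
\end{equation}
We have $k>0$, and $k/r\to1$ at infinity. At the origin,
\[
k=k_0s+O(s^2),\qquad V(0)=1+dk_0 .
\]

\begin{proof}[Proof of Proposition \ref{prop:point}(1)]
Define
\[
P=\dot k-y,\qquad D=2k-\dot k,\qquad C=\tfrac q2k^2-D,\qquad\mu=r^{d-2}Q^2 .
\]
The product $\mu P$ is the classical Pohozaev function. From \eqref{eq:system},
\[
\ddot k=(2k-d+2)\dot k-2s+(2-qk)X,\qquad\dot\mu=-(2k-d+2)\mu .
\]
Substituting these, we find
\begin{equation}\label{eq:three}
\pa_t(\mu P)=2\mu(y-s),\qquad\pa_t(\mu D)=q\mu k\big(X-\tfrac d2k\big),\qquad\pa_t(\mu C)=q\mu k(k-s).
\end{equation}
The functions $\mu P$, $\mu D$, $\mu C$ are $O(r^d)$ at the origin and decay exponentially at infinity. We use the following fact three times. If $F$ tends to $0$ at both ends of an interval, and $\dot F$ is a positive multiple of a nonincreasing function, then $F\ge0$ on that interval.

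First, $(y-s)/s=\frac2{d+2}V-1$ is strictly decreasing. Hence $\mu P$ is strictly increasing and then strictly decreasing, and
\begin{equation}\label{eq:P}
P>0,\qquad\dot k=P+y>0 .
\end{equation}

Second, suppose that $D<0$ on a maximal interval, possibly unbounded. On this interval
\[
\pa_t\log(X/k)=D/k-qk<0 .
\]
So $X/k-\frac d2$ is decreasing there, and \eqref{eq:three} gives $\mu D\ge0$, a contradiction. Hence $D\ge0$, that is, $\dot k\le2k$.

Third, $\pa_t(k/s)=-D/s\le0$, so \eqref{eq:three} gives $C\ge0$. Moreover $k_0>1$. Otherwise $k\le s$ everywhere, with strict inequality for large $r$, and $\mu C$ could not tend to $0$ at both ends.

Now let $\phi=V^{-1/2}$. Since $\dot\phi=\frac q2k\phi$, we have
\[
4s^2\pa_s^2\phi=\ddot\phi-2\dot\phi=\tfrac q2C\phi\ge0 .
\]
Thus $\phi$ is convex in $s$, and it lies above its tangent line $\phi(0)(1+k_0s/d)$. With $e^{2t_0}=d/k_0$, this gives
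\[
X\le\frac{(1+dk_0)s}{(1+k_0s/d)^2}=\frac d4\Big(d+\frac1{k_0}\Big)\sech^2(t-t_0).
\]
Since $k_0>1$, \eqref{eq:bubble} follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:point}(2)]
Set
\[
n=\frac{(d-1)(d-3)}4,\qquad\vartheta=a-P,\qquad B=\big(a-\tfrac32\big)^2 .
\]
By \eqref{eq:system} and the definition of $P$,
\begin{equation}\label{eq:alg}
s=a^2+\vartheta-n+\tfrac d2y,\qquad m_-=B+P+y,\qquad m_+=B+5P+(3-q)y .
\end{equation}
We will also use the bound
\begin{equation}\label{eq:ymax}
0<y\le\frac{d(d+1)}{2(d+2)},
\end{equation}
which follows from \eqref{eq:bubble}, and the identities
\begin{equation}\label{eq:quartic}
B+a=(a-1)^2+\tfrac54,\qquad B+5a=(a+1)^2+\tfrac54,\qquad(B+a)(B+5a)=\big(a^2+\tfrac14\big)^2+5 .
\end{equation}

\step{1. A dichotomy.}
We claim that at each point
\begin{equation}\label{eq:dich}
\text{either}\quad\vartheta\le0,\qquad\text{or}\quad d\ge4,\quad0<P<a,\quad s\le aP+\frac{3d}{2(d+2)}\,y .
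\end{equation}
Let $\mu_1=\mu/r$, so that $\dot\mu_1=-2(a+1)\mu_1$. By \eqref{eq:three}, $\dot P=(2a+1)P+2(y-s)$. Inserting the expression \eqref{eq:alg} for $s$, we get
\begin{equation}\label{eq:theta}
\pa_t(\mu_1\vartheta)=\mu_1\big((d-1)y-2n\big).
\end{equation}
Also $\mu_1\vartheta\to0$ at infinity. If $d\le3$, then $n\le0$, and so $\vartheta\le0$ everywhere.

Let $d\ge4$, and define
\[
c_d=\frac{d(d-1)}{d+2},\qquad J=\mu_1\big(2n-c_dy-2(a+1)\vartheta\big).
\]
We have $\dot y=\big(\frac32q-q(a+1)\big)y$ and $(2+q)c_d=2(d-1)$. With \eqref{eq:theta}, this yields
\[
\dot J=-\mu_1\big(2\dot a\,\vartheta+\tfrac32qc_d\,y\big).
\]
So $J$ decreases wherever $\vartheta\ge0$.

Suppose $\vartheta(t_1)>0$, and let $t_2\in(t_1,\infty]$ be the next zero of $\vartheta$. If $t_2=\infty$, then $J(t)\to0$ as $t\to t_2$. If $t_2<\infty$, then $\dot\vartheta(t_2)\le0$. In that case \eqref{eq:theta} gives $2n\ge(d-1)y\ge c_dy$ at $t_2$, so $J(t_2)\ge0$. In both cases $J(t_1)\ge0$. At $t_1$, we deduce from \eqref{eq:alg} that
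\[
s\le a^2-a\vartheta+\frac{d-c_d}2\,y=aP+\frac{3d}{2(d+2)}\,y .
\]
Finally, $0<P<a$ by \eqref{eq:P} and $\vartheta>0$. This proves \eqref{eq:dich}.

\step{2. The cases $d=2$ and $d\ge4$.}
Here $3-q>0$, so $m_\pm>0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\sqrt{m_+m_-}\ge\sqrt{(B+P)(B+5P)}+\sqrt{3-q}\;y .
\end{equation}

Suppose the second alternative of \eqref{eq:dich} holds. Since $B\ge\frac PaB$, \eqref{eq:quartic} gives
\[
\sqrt{(B+P)(B+5P)}\ge\frac Pa\sqrt{(B+a)(B+5a)}\ge aP .
\]
Moreover $\frac{3d}{2(d+2)}\le\sqrt{3-q}$. Indeed, the two sides are separated by $\sqrt2$ for $d=4,5$, and by $\frac32$ for $d\ge6$. Hence $\sqrt{m_+m_-}\ge s$.

Suppose instead that $\vartheta\le0$, that is, $P\ge a$. Then \eqref{eq:quartic} and \eqref{eq:CS} give
\[
\sqrt{m_+m_-}\ge a^2+\tfrac14+\sqrt{3-q}\;y .
\]
On the other hand, by \eqref{eq:alg} and \eqref{eq:ymax},
\[
s\le a^2+\frac14-\frac{(d-2)^2}4+\frac d2y\le a^2+\frac14+\theta_d\,y,
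\]
where
\[
\theta_d=\frac d2-\frac{(d-2)^2(d+2)}{2d(d+1)}=\frac32+\frac{d-8}{2d(d+1)} .
\]
It remains to check that $\theta_d^2\le3-\frac4d$. For $d=2,4,5$, we have $\theta_d=1,\frac75,\frac{29}{20}$ and $3-\frac4d=1,2,\frac{11}5$ respectively. For $d\ge6$, the inequality $d^2-24d+200>0$ gives $\theta_d\le\frac{38}{25}$, and $(\frac{38}{25})^2<\frac73$. So again $\sqrt{m_+m_-}\ge s$.

\step{3. The cases $d=1$ and $d=3$.}
Here $n=0$ and $P\ge a$. Thus
\[
m_-\ge B+a+y>0,\qquad m_+\ge B+5a+(3-q)y>0,\qquad0<s\le a^2+\tfrac d2y .
\]
For the positivity of $m_+$ when $d=1$, we used \eqref{eq:quartic} and $y\le\frac13$.

If $d=1$, then $a=k>0$, and expanding gives
\[
m_+m_--s^2\ge\big(\tfrac12-y\big)a^2+4ay+\tfrac{81}{16}-\tfrac54y^2>0 .
\]
If $d=3$, then $y\le\frac65$, so $\frac12-\frac y3\ge\frac1{10}$. Expanding, and then minimizing over $a$, gives
\begin{align*}
m_+m_--s^2&\ge\big(\tfrac12-\tfrac y3\big)a^2-\tfrac43ay+\tfrac{81}{16}+6y-\tfrac7{12}y^2\\
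&\ge\tfrac{81}{16}+6y-\tfrac{181}{36}y^2\ge\tfrac{81}{16}-y>0 .
\end{align*}
This proves \eqref{eq:key} in every dimension.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fail}]
By \eqref{eq:L12}, $L_2=-\Delta-\frac2dkV$ and $L_1\le L_2$. By \eqref{eq:emden}, the quadratic form of $L_2$ in the class $l=2$ is
\[
\int_\RR\Big(\dot{\tilde v}^2+\Big(\frac{(d+2)^2}4-\frac2dkX\Big)\tilde v^2\Big)dt .
\]
The function $k$ increases from $0$ to $\infty$, and $\dot k\le2k$. Hence $I=\{t:\ \frac35d\le k\le\frac7{10}d\}$ is an interval of length at least $\frac12\log\frac76$. Its first Dirichlet eigenvalue is therefore less than $1700$.

By \eqref{eq:system} and $\dot k>0$, we have $X>k(d-2-k)$. Since $2\xi^2(1-\xi)\ge\frac{36}{125}$ for $\frac35\le\xi\le\frac7{10}$, on $I$ we obtain
\[
\frac{(d+2)^2}4-\frac2dkX\le-\frac{19}{500}d^2+3d+1 .
\]
The right side is less than $-1700$ for $d\ge260$. We take for $\tilde v$ the first Dirichlet eigenfunction of $I$, extended by zero.
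\end{proof}

\section{Resolvent estimates for $\calH_b$}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem:apriori}]
\mbox{}

\step{1. The tail of the potential.}
We claim that for $R\ge4/b$,
\begin{equation}\label{eq:tail}
\|(1-\chi_R)\calV_b\|_\WA\lesssim e^{-c/b}R^{-2},\qquad
\|(1-\chi_R)\calV_b\|_{\dot H^\sigma\to\dot H^\sigma}\lesssim_\sigma R^{-2}.
\end{equation}
By \eqref{eq:Vb}, a dyadic partition of unity gives
\[
(1-\chi_R)\calV_b=e^{-c/b}\sum_{j\ge0}(2^jR)^{-2}\,v_j\big(x/(2^jR)\big),
\]
with $v_j$ uniformly bounded in $H^d$. Both norms in \eqref{eq:tail} are dilation invariant, and both are controlled by the $H^d$ norm. For the second one, this follows from the fractional Leibniz rule and Sobolev embedding, since $0<\sigma<\frac d2$. Summing over $j$ proves \eqref{eq:tail}. The same argument shows that multiplication by $\calV_b$ is bounded on $\dot H^\sigma$.

\step{2. The eigenfunction belongs to $\WA$.}
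We have $(\calH_b^{\rm f}-z)Y=-\calV_bY$ and $\Im z<b\sigma$. Differentiate $e^{-itz}e^{it\calH_b^{\rm f}}Y$ in $t$ as a tempered distribution, and integrate over $(0,\infty)$ using \eqref{eq:decay}. This gives $Y=-\calS_b(z)\calV_bY$. Equivalently, for any $R$,
\begin{equation}\label{eq:split}
Y+\calS_b(z)(1-\chi_R)\calV_bY=-\calS_b(z)\chi_R\calV_bY .
\end{equation}
By elliptic regularity $Y$ is smooth, so the right side belongs to $\dot H^\sigma\cap\WA$. Choose $R$ large, depending on $b$, $\sigma$ and $z$. By \eqref{eq:tail}, the operator $\calS_b(z)(1-\chi_R)\calV_b$ then has norm at most $\frac12$ on both $\dot H^\sigma$ and $\WA$. The Neumann series for $Y$ converges in both spaces, so $Y\in\WA$.

\step{3. The uniform estimate.}
Now take $R=4/b$ in \eqref{eq:split}, so that $\chi_R\calV_bY=\rho\,\calU_bZ$. By \eqref{eq:SA} and \eqref{eq:tail},
\[
\|Y\|_\WA\lesssim b^{-1}\|Z\|_\WA+b^{-1}e^{-c/b}\|Y\|_\WA .
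\]
For small $b$, this gives $\|Y\|_\WA\lesssim b^{-1}\|Z\|_\WA$. The lemma follows by multiplying \eqref{eq:split} by $\rho$ and using \eqref{eq:SA} and \eqref{eq:tail} once more.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
We allow $b=0$, with $\tau=t$ and $\sinh(bt)/b=t$.

\step{1. The decomposition.}
By \eqref{eq:group}, for $t>0$ the operator $T_b(t)=\rho\,e^{it\Delta_b}\rho$ has the kernel
\[
\rho(x)\rho(x')\,\omega_b(t)\exp\Big(\frac{i|e^{-bt}x-x'|^2}{4\tau}\Big),\qquad
\omega_b(t)=\Big(4\pi i\,\frac{\sinh bt}b\Big)^{-\frac d2}.
\]
A kernel in $L^1_{x'}H^d_x$ defines a compact operator from $L^\infty$ to $H^d$, as one sees by approximating it with simple functions of $x'$. In particular, it defines a compact operator on $\WA$. So $T_b(t)$ is compact on $\WA$, and by dominated convergence it is norm-continuous in $(b,t)\in[0,1]\times(0,\infty)$. By \eqref{eq:decay}, it is also uniformly bounded.

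Let $t\ge1$. We have $\sinh(bt)/b=e^{bt}\tau$ and $\tau^{-1}\le t^{-1}+2b$. Also $|\omega_b'|\lesssim(t^{-1}+b)|\omega_b|$. Since $\sigma_0<\frac d2$, it follows that
\begin{equation}\label{eq:omega}
e^{\sigma_0bt}\big((t^{-1}+b)|\omega_b(t)|+|\omega_b'(t)|\big)\lesssim t^{-\frac d2-1}.
\end{equation}
The exponential in the kernel differs from $1$ by $O\big(\tau^{-1}(\la x\ra+\la x'\ra)^{d+2}\big)$, and its $x$-derivatives of orders $1,\dots,d$ obey the same bound. By the choice of $\rho$, we get $\|T_b(t)-\omega_b(t)\Pi\|\lesssim\tau^{-1}|\omega_b(t)|$. Therefore
\begin{equation}\label{eq:Tt}
\tilde T_b(t):=T_b(t)-\mathbf 1_{t\ge1}\,\omega_b(t)\Pi\qquad\text{satisfies}\qquad e^{\sigma_0bt}\|\tilde T_b(t)\|\lesssim\la t\ra^{-\frac d2-1}.
\end{equation}
We define
\[
K_b(E)=-i\int_0^\infty e^{-itE}\tilde T_b(t)\,dt,\qquad\gamma_b(E)=-i\int_1^\infty e^{-itE}\omega_b(t)\,dt .
\]

\step{2. Convergence.}
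By \eqref{eq:Tt} and dominated convergence, $e^{\sigma_0b_nt}\tilde T_{b_n}\to\tilde T_0$ in $L^1(dt)$ for the operator norm. The points $E_n-i\sigma_0b_n$ lie in the closed lower half-plane. This proves (2). With the Riemann--Lebesgue lemma on that half-plane, it also proves the part of (1) concerning $K$.

For $E\ne0$ and $t_*\ge1$, integration by parts and \eqref{eq:omega} give
\begin{equation}\label{eq:ibp}
\int_{t_*}^\infty e^{-itE}\omega_b\,dt=\frac1{iE}\Big(e^{-it_*E}\omega_b(t_*)+\int_{t_*}^\infty e^{-itE}\omega_b'\,dt\Big)=O\big(|E|^{-1}t_*^{-\frac d2}\big).
\end{equation}
With $t_*=1$, this completes (1). It also defines a continuous function $\gamma_0$ on $\{\Im E\le0\}\setminus\{0\}$, and shows that $\gamma_{b_n}(E_n)\to\gamma_0(E)$ when $E\ne0$. For $d\ge3$, the integral defining $\gamma_b$ is dominated by $\int_1^\infty t^{-d/2}dt$, so both conclusions extend to $E=0$.

For $\Im E<0$, we have
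\[
K_0(E)f+\gamma_0(E)\Pi f=\rho(\Delta-E)^{-1}(\rho f)=\rho\,G_E*(\rho f).
\]
Letting $E$ approach the real axis proves (3). If $d\le2$ and $\int\rho f=0$, the divergent constant in $G_E$ drops out of the convolution. Letting $E\to0$ then gives the formula for $K_0(0)$ in (4).

\step{3. Divergence at the threshold for $d\le2$.}
Let $\epsilon=b+|E|$ be small.

Suppose $d=2$. For $1\le t\le\epsilon^{-1}$, we have $e^{-itE}\,b/\sinh(bt)=t^{-1}+O(\epsilon)$. The integral over $t\ge\epsilon^{-1}$ is $O(1)$. This follows from \eqref{eq:ibp} if $|E|\ge b$, and from absolute convergence and $\sigma_0<1$ if $|E|\le b$. Hence
\[
|\gamma_b(E)|=\frac1{4\pi}|\log\epsilon|+O(1).
\]

Suppose $d=1$. The substitution $v=e^{-2bt}$ gives a Beta integral:
\[
\int_0^\infty e^{-itE}\Big(\frac b{\sinh bt}\Big)^{\frac12}dt=\Big(\frac\pi{2b}\Big)^{\frac12}\frac{\Gamma(\zeta)}{\Gamma(\zeta+\frac12)},\qquad\zeta=\frac14+\frac{iE}{2b}.
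\]
Here $\Re\zeta\ge\frac14-\frac{\sigma_0}2>0$. By Stirling's formula, the quotient of Gamma functions has modulus comparable to $|\zeta|^{-1/2}$ on this half-plane. The integral over $(0,1)$ is $O(1)$, so $|\gamma_b(E)|\gtrsim\epsilon^{-1/2}$. This proves (4).
\end{proof}

\end{document}
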